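\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ps}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
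\numberwithin{equation}{section}

\title[Nodal threefolds with torsion]{The minimal number of nodes for an Artin--Mumford obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how many nodes are needed to produce torsion in the third cohomology group of the resolution of a nodal threefold. For double covers of $\Ps^3$ branched along a surface of degree $d\geq 8$ the minimum is $(3d^2-9d+8)/2$. For hypersurfaces of degree $d$ in $\Ps^4$ at least $d^3/8$ nodes are needed, and for $d\geq 1000$ the minimum is $3(d-1)^3/4$ if $d$ is odd and $d(3d^2-9d+8)/4$ if $d$ is even. We also give the equations of the extremal threefolds.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a complex threefold which is either a hypersurface of degree $d$ in $\Ps^4$ or a double solid, that is, a double cover of $\Ps^3$ branched along a surface of even degree $d$. Assume that all singularities of $X$ are nodes and let $\tilde X$ be the blow-up of the nodes. The \emph{Artin--Mumford invariant} $T(X)$ is the torsion subgroup of $H^3(\tilde X,\Z)$. It is the Brauer group of $\tilde X$ and a stable birational invariant. We say that $X$ \emph{has torsion} if $T(X)\neq 0$. A smooth $X$ has no torsion, and the subject of this paper is the smallest number of nodes for which torsion occurs.

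The vanishing cycles of the nodes span a sublattice of the middle homology of a smoothing of $X$. They are linearly dependent if and only if $X$ is not factorial, and the sublattice fails to be primitive if and only if $X$ has torsion; see \cite{Cle,Dim,Wer}. The first property is governed by the Hilbert function of the nodes, and Cheltsov \cite{ChelDS,ChelHS} proved that it requires $d(d-1)/2$ nodes on a double solid and $(d-1)^2$ nodes on a hypersurface. The second property is not seen by Hodge theory, and the known results concern small degrees.

Artin and Mumford \cite{AM} found a quartic double solid with torsion and $10$ nodes. Endra\ss{} \cite{EndDS} showed that their family is the only family of nodal quartic double solids with $2$-torsion. Sextic examples were given in \cite{IKP,BeaSex}, and Kuznetsova \cite{Kuz} proved that the nodal sextic double solids with $2$-torsion lie in four families, whose general members have $31$, $32$, $35$ and $40$ nodes. There are octic double solids with $2$-torsion \cite{AMG} and singular quartic threefolds with torsion \cite{Huh}. Schimannek \cite{Sch} found quintics with $2$-torsion and $48$ or $54$ nodes, and octic double solids with $3$-torsion and $100$ or $104$ nodes. To our knowledge the minimum was not known for double solids in any degree $d\geq 8$, nor for hypersurfaces in any degree $d\geq 4$, and neither was its order of growth.

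Our first result is valid in every degree.

\begin{theorem}\label{thmA}
A nodal hypersurface of degree $d$ in $\Ps^4$ with fewer than $d^3/8$ nodes has no torsion. If $X$ is a nodal double solid with branch surface of degree $d$ and fewer than $d^3/8$ nodes, then $T(X)$ is a $2$-group.
\end{theorem}

Thus on a hypersurface torsion needs cubically many nodes, whereas non-factoriality needs quadratically many. On double solids $2$-torsion appears earlier, and the direct generalization of the Artin--Mumford example turns out to be extremal.

\begin{theorem}\label{thmB}
Let $d\geq 8$ be even. The minimal number of nodes of a nodal double solid $y^2=F$ with $\deg F=d$ and with torsion is
\[ \tfrac12(3d^2-9d+8).\]
If $d\geq 10$ and the minimum is attained, then $F$ is the determinant of a symmetric $4\times 4$ matrix of forms with diagonal degrees $1,1,1,d-3$.
\end{theorem}

For hypersurfaces put
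\[ \nu(d)=(d-3)\left\lceil \frac{3d^2}{4}\right\rceil+2d=
\begin{cases} \frac34(d-1)^3 & \text{if $d$ is odd,}\\[2pt]
\frac14 d(3d^2-9d+8) & \text{if $d$ is even.}\end{cases}\]

\begin{theorem}\label{thmC}
Let $d\geq 1000$. The minimal number of nodes of a nodal hypersurface $V(F)\subset \Ps^4$ of degree $d$ with torsion is $\nu(d)$. If the minimum is attained, then there are a symmetric $3\times3$ matrix $q$ of linear forms, a vector of forms $A$ and forms $h,R$ such that
\[ F=\begin{cases} A^tqA+R\det q & \text{if $d$ is odd,}\\
h^2+A^t\adj(q)A+R\det q & \text{if $d$ is even.}\end{cases}\]
\end{theorem}

We did not optimize the constant $1000$. Examples with $\nu(d)$ nodes exist for all $d\geq 4$, so for $4\leq d<1000$ the minimum lies between $d^3/8$ and $\nu(d)$; we do not determine it. For sextic double solids we do not exclude odd torsion with $27$ to $30$ nodes.

The proofs run as follows. The nodal hypersurface, or the branch surface, becomes a smooth divisor on the blow-up of projective space. If there are few nodes then this divisor is big, and a theorem of Goresky and MacPherson replaces the Lefschetz theorem on a Zariski open set. This suffices, because a Brauer class is determined on any open set. Positivity is used here in the same way as in Nori's weak Lefschetz theorem \cite{Nori}.

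The $2$-torsion of a double solid comes from even sets of nodes \cite{EndDS}, whose size can be computed by Riemann--Roch \cite{Cat,EndEven}. We bound it by combining duality with estimates for a Hilbert function on general linear sections, as is done for non-factorial threefolds in \cite{Klo}. The required estimates come from a quadratic form whose discriminant is divisible by a power of $F$.

On a hypersurface we extend the Brauer class to the complement of a divisor $G\subset\Ps^4$ of small degree. Its residues split over $X\cap G$. Hence $X\cap G$ is singular along a curve of large degree, and this forces nodes on $X$. A rough count shows that $G$ is a cubic. An exact count then finishes the proof.

Section~\ref{secLef} contains the Lefschetz type results. In Section~\ref{secBr} we collect facts on Brauer groups and prove Theorem~\ref{thmA}. Double solids are treated in Section~\ref{secDS}. The reduction to cubics is carried out in Section~\ref{secHS}, and Theorem~\ref{thmC} is proved in Section~\ref{secCub}.

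\section{Goresky's and MacPherson's result}\label{secLef}
Throughout, $\ell$ is a prime number, $S_k$ is the space of forms of degree $k$ on the projective space at hand, and $H$ is a hyperplane or its class.

\begin{theorem}[{Goresky--MacPherson \cite[Part II, 1.2]{GM}}]\label{thmGM}
Let $U$ be a smooth connected variety of dimension $n$ and let $\varphi:U\to\Ps^M$ be a morphism with finite fibres. Let $H_\delta$ be the $\delta$-neighbourhood of a hyperplane $H$ in the Fubini--Study metric. For all sufficiently small $\delta>0$ the pair $(U,\varphi^{-1}(H_\delta))$ is $(n-1)$-connected. For general $H$ the same holds for $(U,\varphi^{-1}(H))$.
\end{theorem}

\begin{corollary}\label{corBig}
Let $Y$ be a smooth projective variety of dimension $n$, let $D\subset Y$ be a smooth divisor and let $U\subset Y$ be a dense Zariski open set. Suppose that some linear system $|mD|$ has no base points on $U$ and defines a morphism with finite fibres on $U$.
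\begin{enumerate}
\item If $n\geq3$, then a class in $H^2(Y,\Z/\ell)$ which vanishes on $D$ vanishes on $U$.
\item If $n\geq 4$ and $\alpha\in H^2(D,\Z/\ell)$, then $\alpha|_{D\cap U}$ extends to $U$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $s$ be an equation of $D$ and extend $s_0=s^m$ to a basis $s_0,\dots,s_M$ of $H^0(Y,mD)$. Put
\[ U_\delta=\Big\{y\in U : |s_0(y)|^2<\delta \sum |s_i(y)|^2\Big\}.\]
This set contains $D\cap U$. Since $Y$ is compact, for small $\delta$ it lies in a tubular neighbourhood of $D$, which retracts onto $D$. By Theorem~\ref{thmGM} the map $H^2(U,\Z/\ell)\to H^2(U_\delta,\Z/\ell)$ is injective if $n\geq 3$ and bijective if $n\geq4$. Both statements follow.
\end{proof}

\begin{definition}
Fix $d$ and a finite set $\Sigma\subset\Ps^n$. A nonzero form $P$ of degree $k\geq 1$ is \emph{admissible} if there is an integer $\mu>2k/d$ such that $P$ has multiplicity at least $\mu$ at each point of $\Sigma$.
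\end{definition}

We write $\tilde\Ps$ for the blow-up of $\Ps^n$ along $\Sigma$ and $E_p$ for the exceptional divisors.

\begin{lemma}\label{lemAdm}
\begin{enumerate}
\item If $n=3$ and $\#\Sigma<d^3/8$, then there is an admissible form.
\item Let $U$ be the complement of the common zero locus of a nonempty set of admissible forms. Then some multiple of $dH-2\sum E_p$ has no base points on $U$ and defines a morphism with finite fibres on $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) take $k=\lceil \mu d/2\rceil-1$. If $\mu$ is large then $\binom{k+3}{3}>\#\Sigma\binom{\mu+2}{3}$.

For (2) let $P$ be admissible. The forms in $P^2S_{\mu d-2k}$ are sections of $\mu(dH-2\sum E_p)$, and they embed $\Ps^n\setminus V(P)$. Cover $U$ by finitely many such open sets and take a common multiple of the numbers $\mu$.
\end{proof}

\section{Brauer groups of nodal threefolds}\label{secBr}
We use the following facts about a smooth connected complex variety $U$; see \cite{CTS}. There is an exact sequence
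\[ 0\to \Pic(U)/\ell\to H^2(U,\Z/\ell)\to \Br(U)[\ell]\to 0.\]
We call a class \emph{algebraic} if it comes from $\Pic(U)$. The group $\Br(U)$ consists of the elements of $\Br(\C(U))$ whose residues along all prime divisors of $U$ vanish. In particular, a class in $H^2(U,\Z/\ell)$ that is algebraic on a dense Zariski open set is algebraic. If $G\subset U$ is a reduced divisor and $\beta\in\Br(U\setminus G)[\ell]$, then the residue of $\beta$ is an \'etale $\Z/\ell$-cover of $G_{\reg}$. Taking residues commutes with restriction to smooth subvarieties transversal to $G_{\reg}$. Finally, $\Br(\Ps^n)=0$.

\begin{notation}
From now on $X$ is a nodal hypersurface in $\Ps^4$ or a nodal double solid, $\Sigma$ is its set of nodes and $N=\#\Sigma$. Since $H^2(\tilde X,\cO)=0$ we have $\Br(\tilde X)\cong T(X)$.

For a hypersurface, $\tilde X$ is a smooth divisor of class $dH-2\sum E_p$ on $\tilde\Ps$. For a double solid with branch surface $B=V(F)$, the strict transform $\tilde B$ is such a divisor, and $\pi:\tilde X\to\tilde\Ps$ is the double cover branched along $\tilde B$. Its involution is denoted by $\tau$.
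\end{notation}

\begin{proposition}\label{prpExt}
Let $X\subset\Ps^4$ be a nodal hypersurface and let $U$ be as in Lemma~\ref{lemAdm}. For each $\alpha\in\Br(\tilde X)[\ell]$ there is a class $\beta\in\Br(U)[\ell]$ that agrees with $\alpha$ on $X\cap U$.
\end{proposition}
\begin{proof}
Lift $\alpha$ to $H^2(\tilde X,\Z/\ell)$ and apply Corollary~\ref{corBig}(2) to $\tilde X\subset\tilde\Ps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $X$ be a hypersurface with $N<d^3/8$ and let $v\notin\Sigma$. Lemma~\ref{lemAdm}(1), applied to the projection of $\Sigma$ from $v$, gives an admissible form defining a cone with vertex $v$. Choose one such form $P_1$, and a second one $P_2$ with vertex outside $V(P_1)$. All components of $V(P_2)$ contain this vertex, so $V(P_1,P_2)$ has codimension two. Its complement $U$ satisfies $\Br(U)=\Br(\Ps^4)=0$. Proposition~\ref{prpExt} now gives $T(X)=0$.

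Let $X$ be a double solid with $N<d^3/8$, let $P$ be admissible and let $\ell$ be odd. Write $\alpha\in H^2(\tilde X,\Z/\ell)$ as $\alpha_++\alpha_-$ with $\tau^*\alpha_\pm=\pm\alpha_\pm$. The class $\alpha_+$ comes from $\tilde\Ps$ and is algebraic. The class $\alpha_-$ vanishes on the ramification divisor $D$, since $\tau$ fixes $D$ pointwise. As $2D=\pi^*\tilde B$, Lemma~\ref{lemAdm}(2) and Corollary~\ref{corBig}(1) show that $\alpha_-$ vanishes over $\Ps^3\setminus V(P)$. Hence $\alpha$ is algebraic.
\end{proof}

All our examples will be produced by the next lemma. It uses the quaternion algebra ramified along a triangle, which also appears in \cite{HPT}. We regard a double solid as a hypersurface in $\Ps(1,1,1,1,d/2)$.

\begin{lemma}\label{lemTri}
Let $d\geq4$ and let $X$ be nodal with equation $\Phi+x_0x_1x_2R=0$, where $\Phi$ is fixed and $R\in S_{d-3}$ is general. Suppose that for $\{i,j,k\}=\{0,1,2\}$ the divisor $X\cap V(x_i)$ is reduced and that $x_j/x_k$ is a nonzero square in the function field of each of its components. Then $T(X)$ has an element of order two.
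\end{lemma}
\begin{proof}
The open set $U=\{x_0x_1x_2\neq0\}$ of the ambient space is isomorphic to $(\C^*)^2\times\C^2$. The generator of $H^2(U,\Z/2)$ maps to the symbol $\beta=(x_0/x_2,x_1/x_2)$, whose residue along $V(x_i)$ is $x_j/x_k$. Therefore $\beta|_X$ is unramified on $X_{\reg}$. It lies in $\Br(\tilde X)$, because the exceptional quadrics are simply connected.

Theorem~\ref{thmGM}, applied to the linear system spanned by $\Phi$ and $x_0x_1x_2S_{d-3}$, gives $H^2(U)\cong H^2(X\cap U)$ with any coefficients. So $H^2(X\cap U,\Z)\cong\Z$ is pure of weight four. Chern classes of line bundles have weight two, hence they vanish. Thus the generator of $H^2(X\cap U,\Z/2)$ is not algebraic, and $\beta|_X\neq0$.
\end{proof}

We will need the following result twice. A sheaf $\cF$ on $\Ps^n$ is called ACM if $\bigoplus_j H^0(\cF(j))$ is a Cohen--Macaulay module.

\begin{theorem}[{Beauville \cite[Theorems A and B]{BeaDet}, cf.\ \cite{Cat}}]\label{thmBea}
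An ACM sheaf $\cF$ of dimension $n-1$ on $\Ps^n$ has a minimal resolution $0\to L_1\to L_0\to\cF\to0$ by sums of line bundles. Suppose that $\cF$ is torsion free of rank one on an integral hypersurface $V(F)$ of degree $d$, and that it has a symmetric isomorphism to $\mathcal{H}om(\cF,\cO_{V(F)}(d+t))$. Then one can take $L_1=L_0^*(t)$, with the map given by a symmetric matrix of determinant $F$.
\end{theorem}

\section{Double solids with torsion}\label{secDS}
In this section $X$ is a nodal double solid $y^2=F$ with $d=2m\geq 6$, and $\alpha\in H^2(\tilde X,\Z/2)$ is a class which is not algebraic.

We first attach an even set of nodes to $\alpha$, following \cite{EndDS}. Let $j$ be the inclusion of $\tilde\Ps\setminus\tilde B$. The trace gives an exact sequence $0\to\Z/2\to\pi_*\Z/2\to j_!\Z/2\to0$. Since $\tilde B$ is simply connected, we obtain a complex
\begin{equation}\label{eqTrace}
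H^2(\tilde\Ps,\Z/2)\stackrel{\pi^*}{\to}H^2(\tilde X,\Z/2)\stackrel{\pi_*}{\to}H^2(\tilde\Ps,\Z/2)\to H^2(\tilde B,\Z/2)
\end{equation}
which is exact at the second term. Write $\pi_*\alpha=\epsilon H+\sum_{p\in w}E_p$ with $\epsilon\in\{0,1\}$ and $w\subset\Sigma$. Let $C_p=E_p\cap\tilde B$, a $(-2)$-curve, and put $C_w=\sum_{p\in w}C_p$ and $e=d-4+\epsilon$. As $\pi_*\alpha$ vanishes on $\tilde B$, there is a divisor $L$ on $\tilde B$ with
\[ 2L\sim eH-C_w.\]
The canonical class of $\tilde B$ is $K=(d-4)H$, so $K-L\sim L-\epsilon H+C_w$. This class has degree $-1$ on each component of $C_w$. Hence $h^2(L)=h^0(L-\epsilon H)$. Riemann--Roch gives $\chi(L)=2\binom{m+1}{3}+(\epsilon m-\#w)/4$, that is,
\begin{equation}\label{eqRR}
\#w=8\binom{m+1}{3}+\epsilon m-4h^0(L)-4h^0(L-\epsilon H)+4h^1(L).
\end{equation}

Since $e<d$, squaring defines a quadratic map $Q:H^0(L)\to H^0(B,\cO(e))=S_e$. For $s\neq0$ the divisor of $Q(s)$ on $\tilde B$ is $2\ddiv(s)+C_w$.

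\begin{lemma}\label{lemSplit}
For each nonzero $s\in H^0(L)$ there is an irreducible surface $Y\subset\Ps^3$, of odd multiplicity in the divisor of $Q(s)$, on which $F$ is not a square.
\end{lemma}
Here $F$ is called a square on $Y$ if $F/x^d$ is a square in $\C(Y)$, for a general linear form $x$.
\begin{proof}
Otherwise the strict transform of the divisor of $Q(s)$ is of the form $\pi_*D$ for an effective divisor $D$ on $\tilde X$. Its class is $eH-\sum\mu_pE_p$, where $\mu_p$ is the multiplicity of $Q(s)$ at $p$. Its restriction to $\tilde B$ is $2\ddiv(s)+C_w-\sum\mu_pC_p$. This restriction is twice a divisor, because $\pi^*\pi_*D=D+\tau D$. So $\mu_p$ is odd precisely for $p\in w$, and $\pi_*[D]=\pi_*\alpha$. By \eqref{eqTrace} the class $\alpha-[D]$ comes from $\tilde\Ps$. Then $\alpha$ is algebraic, a contradiction.
\end{proof}

\begin{lemma}\label{lemHilb}
Let $c_0=m-4+\epsilon$. Then
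\[ h^0(L)\leq\binom{c_0+3}{3}\quad\text{and}\quad h^0(L-H)\leq\binom{c_0+2}{3}.\]
If $h^0(L)=\binom{c_0+3}{3}>0$, then $H^0(L)=S_{c_0}s_0$ for a section $s_0$ of $L-c_0H$.
\end{lemma}
\begin{proof}
We may assume that $H^0(L)\neq0$. The bilinear form of $Q$ is a symmetric map $H^0(L)\otimes\cO\to H^0(L)^*\otimes\cO(e)$ on $\Ps^3$. Its image $\cK$ is torsion free and globally generated. Let $r$ be its rank and $c=c_1(\cK)\geq0$.

The map $H^0(L)\to H^0(\cK)$ is injective, since $Q(s)\neq0$ for $s\neq0$. For $t\in H^0(L-H)$ the expression $x_j\otimes x_it-x_i\otimes x_jt$ pairs with any section of $L$ to a form of degree $e+1<d$ vanishing on $B$, hence to zero. So $H^0(L-H)$ embeds in $H^0(\cK(-1))$. On a general line $\cK$ splits as $\bigoplus\cO(k_i)$, with $k_i\geq0$ and $\sum k_i=c$. Restricting to a general plane and then to a general line gives $h^0(\cK(j))\leq\sum_i\binom{k_i+j+3}{3}$ for $j\geq-1$. By convexity,
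\begin{equation}\label{eqh0}
h^0(L)\leq\binom{c+3}{3}+r-1,\qquad h^0(L-H)\leq\binom{c+2}{3}.
\end{equation}

The form $Q$ descends to a generically nondegenerate form on $\cK$. Its discriminant $\Delta$ is a nonzero form of degree $re-2c$. Along $B$ the form is the square of a linear form, so $F^{r-1}$ divides $\Delta$. Comparing degrees gives
\begin{equation}\label{eqDisc}
2(c_0-c)\geq(r-2)(4-\epsilon).
\end{equation}

Suppose that $r\geq2$. If $c=c_0$, then $r=2$ and $\Delta=F$ up to a constant. Let $s\neq 0$ and let $Y$ have odd multiplicity in $Q(s)$. Divide $s$ by the largest possible power of a local equation of $Y$. The result is a nonzero isotropic vector of a nondegenerate binary form over $\C(Y)$. So the discriminant $F$ is a square on $Y$, contradicting Lemma~\ref{lemSplit}. Therefore $c<c_0$, and \eqref{eqDisc} gives
\[ r-1\leq c_0-c+1<3(c_0-c)\leq\binom{c_0+3}{3}-\binom{c+3}{3}.\]
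By \eqref{eqh0} both inequalities of the lemma hold, the first one strictly.

Suppose that $r=1$. Then $\cK\subset\cO(c)$ and $Q(s)=\Delta P_s^2$ with $P_s\in S_c$. So $\Delta$ vanishes to even order along every curve of $B$. We claim that $\deg\Delta\geq3$. If $V(\Delta)$ is a reduced plane or an irreducible quadric, then the symmetry of intersection multiplicities shows that the divisor of $F$ on it is twice a divisor. The class group of this surface is torsion free, so $F$ is a square on it. If $V(\Delta)$ is a pair of distinct planes, then on each of them $F$ has even order along all curves other than the common line. As $d$ is even, $F$ is a square on both planes. These cases contradict Lemma~\ref{lemSplit}, and so does the case where $\Delta$ is a square. This proves the claim.

Since $\deg\Delta=e-2c\equiv\epsilon \bmod 2$, we get $e-2c\geq4-\epsilon$, that is, $c\leq c_0$. The two inequalities follow from \eqref{eqh0}. If the first is an equality then $c=c_0$. The section $s_0=s/P_s$ is regular, because $2\ddiv(s_0)+C_w$ is the divisor of $\Delta$. Then $H^0(L)=S_{c_0}s_0$ for dimension reasons.
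\end{proof}

\begin{theorem}\label{thmTwo}
Let $X:y^2=F$ be a nodal double solid with $d\geq6$, such that $T(X)$ has an element of order two. Then $N\geq\frac12(3d^2-9d+8)$. If equality holds, then $F$ is the determinant of a symmetric matrix with diagonal degrees $1,1,1,d-3$.
\end{theorem}
\begin{proof}
The asserted bound is $6m^2-9m+4$. Combine \eqref{eqRR} with Lemma~\ref{lemHilb}. For $\epsilon=0$ we find
\[ \#w\geq8\binom{m+1}{3}-8\binom{m-1}{3}=8(m-1)^2>6m^2-9m+4,\]
and for $\epsilon=1$ we find
\[ \#w\geq8\binom{m+1}{3}+m-4\binom m3-4\binom{m-1}{3}=6m^2-9m+4.\]

Suppose that $N$ equals this number. Then $\epsilon=1$, $h^1(L)=0$ and $H^0(L)=S_{c_0}s_0$ with $c_0=m-3$. Let $\cF$ be the direct image of $\cO(L)$ on $B$. Since $L\cdot C_p\in\{0,1\}$, it is reflexive and has the same cohomology as $L$. Multiplication identifies it with $\mathcal{H}om(\cF,\cO_B(d-3))$. By Serre duality $h^1(\cF(j))=h^1(\cF(-1-j))$. In particular $H^1(\cF(-1))=0$, and so $H^0(\cF|_C)=S_{c_0}s_0$ on a general plane section $C$.

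Let $j\geq0$ and $t\in H^0(\cF|_C(-j))$. Then $S_jt\subset S_{c_0}s_0$, so $t/s_0$ is regular and $t\in S_{c_0-j}s_0$. Hence $t$ lifts to $B$, and $H^1(\cF(-j-1))\to H^1(\cF(-j))$ is injective. It follows that $H^1(\cF(j))=0$ for all $j$. So $\cF$ is ACM, and $s_0$ is its only generator of degree at most $0$.

By Theorem~\ref{thmBea} there is a symmetric minimal resolution with generators of degrees $a_i$ and relations of degrees $3-a_i$. A minimal relation of degree at most $1$ would involve only $s_0$, which is not annihilated by a form of degree less than $d$. So $a_i\leq1$ for all $i$, and all generators other than $s_0$ have degree $1$. The diagonal degrees $3-2a_i$ are therefore $d-3,1,\dots,1$, and their sum is $d$.
\end{proof}

\begin{example}\label{exDS}
Let $d=2m\geq4$, let $A_0,A_1,A_2\in S_{m-1}$ and $R\in S_{d-3}$ be general, and consider
\[ y^2=x_1x_2A_0^2+x_0x_2A_1^2+x_0x_1A_2^2+x_0x_1x_2R.\]
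By Bertini's theorem all singular points lie on $x_0x_1x_2=0$. Those with $x_0=0$ and $x_1x_2\neq0$ are the $(m-1)(2m-1)$ solutions of
\[ x_0=y=A_0=x_2A_1^2+x_1A_2^2+x_1x_2R=0.\]
These four functions are local coordinates there, so the points are nodes. A singular point with $x_0=x_1=0$ and $x_2\neq0$ would satisfy $y=A_0=A_1=0$, which has no solution. The point $x_0=x_1=x_2=y=0$ is a node. By symmetry there are $3(m-1)(2m-1)+1=\frac12(3d^2-9d+8)$ nodes. Lemma~\ref{lemTri} shows that this double solid has torsion.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thmB}]
We have $\frac18d^3-\frac12(3d^2-9d+8)=\frac18(d-2)^2(d-8)$. So the statement follows from Theorem~\ref{thmA}, Theorem~\ref{thmTwo} and Example~\ref{exDS}.
\end{proof}

\section{Hypersurfaces with torsion}\label{secHS}
Let $X=V(F)\subset\Ps^4$ be a nodal hypersurface of degree $d$. In the first three lemmas $G$ is a reduced hypersurface of degree $g<d$; we use the same letter for its equation. Recall that a small deformation of $X$ is nodal, with at most one node near each node of $X$ and no other singular points.

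\begin{lemma}\label{lemTang}
Let $Y_0$ be a component of $X\cap G$ and let $\mu$ be the multiplicity of $G$ along $Y_0$. Then $G|_X$ vanishes along $Y_0$ to order exactly $\mu$.
\end{lemma}
\begin{proof}
Let $\gamma$ be the normalization of a general hyperplane section of $Y_0$. This section contains no node. Along $\gamma$, the term of degree $\mu$ in the Taylor expansion of $G(x+z)$ is a nonzero form in $z$ with coefficients in $\cO_\gamma(g-\mu)$. The differential $dF$ is a nowhere vanishing linear form in $z$ with coefficients in $\cO_\gamma(d-1)$. If the order exceeded $\mu$, then the second form would divide the first. The quotient would have regular coefficients in $\cO_\gamma(g-\mu-d+1)$, a line bundle of negative degree.
\end{proof}

The next lemma is a version of the classical count of nodes on a curve of contact of two surfaces; cf.\ \cite{Cat}.

\begin{lemma}\label{lemCurve}
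Let $C$ be a reduced curve along which $X\cap G$ is singular, with no component in $G_{\sing}$. Then $C$ contains at least
\[ (d-g)\deg C+\#(C\cap G_{\sing})\]
nodes of $X$. Moreover, the Hessian of $F|_G$ has rank two at a general point of each component of $C$.
\end{lemma}
\begin{proof}
On the normalization of $C$ we have $dF=\lambda\,dG$ for a rational section $\lambda$ of $\cO(d-g)$. Let $\Pi$ be its polar divisor. Then $\lambda$ and $S_{d-g}$ span a base point free linear system in $\cO(d-g)(\Pi)$. For a small general $R\in S_{d-g}$ the section $\lambda-R$ therefore has $(d-g)\deg C+\deg\Pi$ distinct zeros, all of them at smooth points of $C$ and of $G$. They are nodes of $X'=V(F-RG)$. A point of $C\cap G_{\sing}$ which does not lie under $\Pi$ satisfies $dF=dG=0$, so it is a further node of $X'$. Letting $R$ tend to zero gives the bound.

Each component of $C$ contains a node of $X'$ at which $G$ is smooth. There the Hessian of $F|_G$ is the restriction of a form of rank four to a hyperplane, so its rank is at least two.
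\end{proof}

We also need a count which allows for singular curves inside $G_{\sing}$.

\begin{lemma}\label{lemGenus}
Suppose that $g\geq2$. Let $Y$ be the union of the components of $X\cap G$ not contained in $G_{\sing}$ and let $n=\deg Y$. Let $\bar\Gamma$ be the normalization of a general hyperplane section $\Gamma$ of $Y$. Then $n\geq g(d-g+1)$ and
\[ N\geq\frac{d-1}{2}\big(n(d-5g+2)-\deg K_{\bar\Gamma}\big).\]
\end{lemma}
\begin{proof}
Choose general coordinates and write $F_i,G_i$ for the partial derivatives. By Lemma~\ref{lemTang} the divisor of $G$ on $X$ is $Y+Y'$ with $Y'=\sum\mu_jY_j$, where $\mu_j\geq2$ is the multiplicity of $G$ along $Y_j$. B\'ezout's theorem for $G$ and $G_0$ gives $\deg Y'\leq g(g-1)$. This is the bound for $n$.

The divisor of $G_0^2$ on $X$ contains $Y'$ and has no component in common with $Y$. On the smooth surface $X\cap H$ we thus have $\Gamma\cdot Y'\leq2(g-1)n$. Adjunction gives $2p_a(\Gamma)-2\geq n(d-g-2)$. So the length $\delta$ of $\cO_{\bar\Gamma}/\cO_\Gamma$ satisfies
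\begin{equation}\label{eqDelta}
2\delta\geq n(d-g-2)-\deg K_{\bar\Gamma}.
\end{equation}

Let $\bar Y$ be the normalization of $Y$. Let $\cM$ be the quotient of the sheaf $\cO_{\bar Y}/\cO_Y$ on $Y$ by its largest subsheaf of finite length. Its Hilbert polynomial has the form $\delta t+\text{const}$. Since $X$ has isolated singularities, $F_0$ is not a zero divisor on $\cM$. Hence $\cM'=\cM/F_0\cM$ has length $(d-1)\delta$.

The form $F_iG_0-F_0G_i$ is the derivative of $G$ along a vector field tangent to the affine cone over $X$. The derivatives of the equation of a reduced divisor on a smooth variety lie in its conductor. So these forms annihilate $\cM$ on $X_{\reg}$, and hence everywhere, as $\cM$ has no sections with finite support. It follows that $G_0\cM'$ is annihilated by all $F_i$, that is, by the ideal of $\Sigma$. Therefore $G_0^2\cM'$ is a sheaf on the reduced set of nodes at which $G_0\neq0$. At such a node $G$ is smooth and $Y$ has multiplicity two. There $\cO_{\bar Y}$ is generated by $1$ and at most one further element, so $\cM$ is cyclic. We conclude that $G_0^2\cM'$ has length at most $N$.

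The differentials $dF$ and $dG$ are independent on $Y$ outside a curve, and $dF$ vanishes only at the nodes. As the coordinates are general, $Y\cap V(F_0,G_0)$ is finite. Since $\bar Y$ is Cohen--Macaulay, $\cO_{\bar Y}/(F_0,G_0^2)$ has length $2(g-1)(d-1)n$. It surjects onto $\cM'/G_0^2\cM'$. Hence $N\geq(d-1)(\delta-2(g-1)n)$, and \eqref{eqDelta} gives the result.
\end{proof}

On normal surfaces we use Mumford's rational intersection numbers. For a divisor $Z$ on a normal threefold which is finite over $G$, we write $Z^2H$ for its self-intersection on the preimage of a general hyperplane.

\begin{proposition}\label{prpCubic}
Suppose that $d\geq1000$, that $X$ has torsion and that $N\leq\frac34(d-1)^3$. Then there are a reduced cubic $G$ and a finite map $\rho:\tilde G\to G$ of degree two, with $\tilde G$ normal, such that:
\begin{enumerate}
\item $\rho$ is \'etale over $G_{\reg}$, and exactly one component of $\tilde G$ lies over each component of $G$;
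\item a general plane section of $G$ is at worst nodal, and the map from $\tilde G$ to the normalization of $G$ is branched along every divisor over $G_{\sing}$;
\item there is a reduced divisor $Z\subset\tilde G$ which maps birationally onto the surface $Y$ of Lemma~\ref{lemGenus}, and $Z^2H\geq\frac75d^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\alpha\in\Br(\tilde X)$ have prime order $\ell$. Put $k=\lfloor(d-1)/2\rfloor$ and let $I$ be the ideal of $\Sigma$. Since $k-48\geq0.451d$, we have
\begin{equation}\label{eqFifty}
\dim S_k-\dim S_{k-50}=\sum_{j=0}^{49}\binom{k-j+3}{3}\geq\frac{50}{6}(k-48)^3>\frac34d^3>N.
\end{equation}
So $I_k\neq0$. Its nonzero elements are admissible, and by Proposition~\ref{prpExt} the class $\alpha$ extends to a class $\beta\neq0$ on the complement of the base locus of $I_k$. Let $G$ be the union of the divisors along which $\beta$ is ramified, and let $g=\deg G$. Then $g\geq1$, because $\Br(\Ps^4)=0$. All elements of $I_k$ are divisible by $G$, so $g\leq49$ by \eqref{eqFifty}.

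Let $\tilde G$ be the disjoint union of the normalizations of the components of $G$ in the cyclic extensions of degree $\ell$ given by the residues. It is \'etale over $G_{\reg}$. By Bertini's theorem it induces a connected cover of each component of a general plane section of $G$. The normalization of a rational component must contain at least two branch points, and these lie over singular points of the plane section. Hence $g\geq3$. If $g=3$, the plane section is a smooth cubic, a nodal cubic, a conic with a transversal line, or a triangle. In the last three cases each component has exactly two points over the singular locus, so both are branch points. Thus (1) and (2) hold once we know that $g=3$ and $\ell=2$.

By Lemma~\ref{lemTang}, $X$ and $G$ are transversal at the general point of each component of $Y$. Since $\alpha$ is unramified, the cover $\tilde G$ splits over these components. Choosing one sheet over each of them gives a divisor $Z$ mapping birationally onto $Y$.

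Cut with a general hyperplane. The canonical class of the normalization of $G\cap H$ is $(g-4)H$ minus the conductor, and the conductor contains every curve over $G_{\sing}$. By the Hurwitz formula the canonical class of the surface $\tilde G\cap H$ is $(g-4)H$ minus an effective divisor over $G_{\sing}$. The latter has no component in common with $Z$. Adjunction on the minimal resolution gives $\deg K_{\bar\Gamma}\leq Z^2H+(g-4)n$. Lemma~\ref{lemGenus} now yields
\begin{equation}\label{eqRough}
N\geq\frac{d-1}{2}\big(n(d-6g+6)-Z^2H\big).
\end{equation}

Over a component of $G$ of degree $g_i$, the corresponding part $Z_i$ of $Z$ has degree $n_i\leq g_id$. The Hodge index theorem gives $Z_i^2H\leq n_i^2/(\ell g_i)\leq n_id/\ell$. Using $n\geq g(d-48)$ we obtain
\[ N\geq(d-1)(d-48)\cdot\frac g2\Big(\frac{\ell-1}{\ell}d-6g+6\Big).\]
The last factor is concave in $g$. It is at least $d-36$ if $4\leq g\leq49$, and also if $g=3$ and $\ell\geq3$. Since $(d-48)(d-36)>\frac34(d-1)^2$, we must have $g=3$ and $\ell=2$. Finally, \eqref{eqRough} gives
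\[ Z^2H\geq3(d-2)(d-12)-\tfrac32(d-1)^2\geq\tfrac75d^2.\qedhere\]
\end{proof}

\section{Classes ramified along a cubic}\label{secCub}
Let $X$, $G$, $\tilde G$ and $Z$ be as in Proposition~\ref{prpCubic}. We will show that $G$ is a symmetric determinant and that $F|_G$ is a norm.

\begin{lemma}\label{lemTypes}
The cubic $G$ is of one of the following types:
\begin{enumerate}
\item[(A)] a cone over a plane cubic with at worst nodes, with a line as vertex;
\item[(B)] $G=x_3(x_0x_1-x_2^2)$ in suitable coordinates;
\item[(C)] a cubic whose general hyperplane section has only rational double points.
\end{enumerate}
\end{lemma}
\begin{proof}
If a general hyperplane section has a triple point, then $G$ has a line of triple points and is of type (A). Suppose that this is not the case. We use the classification of cubic surfaces \cite[Section 9.2]{Dol}. If the section is normal, then $G$ is of type (C). If it is irreducible and not normal, then its normalization is the smooth cubic scroll and the conductor has self-intersection $1$. By Proposition~\ref{prpCubic}(2) the conductor is the branch divisor of a double cover, which is impossible. In the remaining case $G$ is the union of a hyperplane and an irreducible quadric. For the same reason the hyperplane class is divisible by two in the class group of the quadric. So the quadric has rank three, and $G$ is of type (B).
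\end{proof}

\begin{notation}
For $l_1,l_2\in\C^3$ put $l_1l_2=\frac12(l_1l_2^t+l_2l_1^t)$. The resulting map $\Ps^2\times\Ps^2\to\Ps^5$ identifies the cubic of singular symmetric matrices with the quotient by the involution $\sigma$ exchanging the factors. Let $h_1,h_2$ be the classes of $\cO(1,0)$ and $\cO(0,1)$.

Let $q$ be a symmetric $3\times3$ matrix of linear forms on $\Ps^4$ such that $G=\det q$ is of one of the above types. The linear space $\Lambda=\{q=0\}$ consists of triple points of $G$. So it is at most a line, and at most a point for types (B) and (C). Put
\[ W=(\Ps^4\setminus\Lambda)\times_{\Ps^5}(\Ps^2\times\Ps^2).\]
Then $W/\sigma=G\setminus\Lambda$, the quotient map is \'etale over $G_{\reg}$, and $\cO(1)$ pulls back to $\cO(1,1)$. The threefold $W$ is a reduced local complete intersection. In particular it is normal if $G$ is. For a section $u$ of $\cO_W(a,b)$ the product $\Nm(u)=u\cdot\sigma^*u$ is a section of $\cO(a+b)$ on $G\setminus\Lambda$, hence a form of degree $a+b$ modulo $G$.

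For types (B) and (C) the preimage $W_H$ of a general hyperplane is the surface in $\Ps^2\times\Ps^2$ cut out by two symmetric bilinear forms. On it $h_1^2=h_2^2=1$ and $h_1h_2=2$.
\end{notation}

\begin{lemma}\label{lemMatrix}
There is a matrix $q$ with $\det q=G$ such that the normalization of $W$ is the part of $\tilde G$ over $G\setminus\Lambda$. For type (A) the space $\Lambda$ is the vertex. Where $G$ has two transversal smooth branches $y_1y_2=0$, the threefold $W$ is given by $t_1t_2=0$, with $t_i^2=y_i$ and $\sigma^*t_i=-t_i$.
\end{lemma}
\begin{proof}
Suppose that $G$ is not normal. Take for $q$ the appropriate one of
\[ \begin{pmatrix}x_0&0&0\\0&x_1&0\\0&0&x_2\end{pmatrix},\qquad
\begin{pmatrix}x_0&x_2&0\\x_2&x_1&0\\0&0&x\end{pmatrix},\qquad
\begin{pmatrix}x_0&0&x_1\\0&x_1&x_0\\x_1&x_0&x_2\end{pmatrix},\]
where $x=x_2$ for type (A) and $x=x_3$ for type (B). At a normal crossing point each of them is analytically equivalent to $\diag(1,y_1,y_2)$. This gives the local description of $W$. So $\tilde G$ and the normalization of $W$ have the same branch divisor on the normalization of $G$. The components of the latter have torsion free class groups, hence the two covers agree.

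Suppose that $G$ is normal, and write $\rho_*\cO_{\tilde G}=\cO_G\oplus\eta$. We claim that the reflexive sheaf $\eta$ is ACM. For type (A) it comes from a line bundle of order two on the plane cubic, and the claim is clear. For type (C) the surface $\tilde G\cap H$ has rational double points and canonical class $-H$. By Kawamata--Viehweg vanishing and duality,
\begin{equation}\label{eqKV}
H^1(\tilde G\cap H,\cO(j))=0\quad\text{for all } j.
\end{equation}
Therefore $H^i(\eta(j-1))\to H^i(\eta(j))$ is surjective for $i=1$ and injective for $i=2$. Since $H^1(\eta(j))=0$ for $j\ll0$ and $H^2(\eta(j))=0$ for $j\gg0$, the claim follows.

On a general plane section $\eta$ has no cohomology, so its minimal resolution is linear. By Theorem~\ref{thmBea}, $\eta(1)$ is the cokernel of a symmetric linear matrix $q$ with $\det q=G$; for type (A) we apply this theorem in the plane. The cover $\tilde G$ is then obtained by taking the square root of a nonzero diagonal entry of $\adj q$. The same holds for $W$, since
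\begin{equation}\label{eqAdj}
\adj(l_1l_2)=-\tfrac14(l_1\times l_2)(l_1\times l_2)^t
\end{equation}
and $\sigma$ changes the sign of the vector product $l_1\times l_2$.
\end{proof}

\begin{lemma}\label{lemNorm}
There are integers $a,b$ with $a+b=d$ and a section $u$ of $\cO_W(a,b)$ such that $F\equiv\Nm(u)$ modulo $G$. For type (A) we have $|a-b|\leq2$. For types (B) and (C) we have $a,b\geq d/5$.
\end{lemma}
\begin{proof}
The pullback of $F$ has even order along every divisor of $\tilde G$ over $G_{\sing}$, as these are ramification divisors. Adding such divisors to $Z$ we obtain an effective divisor $Z^+$ with $Z^++\sigma Z^+=\ddiv(F)$. If $G$ is normal then $Z^+=Z$.

Suppose that $Z^+\sim ah_1+bh_2$ on each component of the normalization of $W$. Units on these components are constant, so $Z^+$ is the divisor of a section $u$ on the normalization with $u\cdot\sigma^*u=F$. Along a double surface of $W$ the involution $\sigma$ is the identity and preserves both branches. So the two restrictions of $u$ have the same square, and they agree up to a sign. If all these signs are $+1$, then $u$ is regular on $W$ in codimension one, and hence everywhere.

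\emph{Type (A).} Here $W$ is a vector bundle over a curve $W_0\subset\Ps^2\times\Ps^2$ cut out by three bilinear forms. The Koszul complex shows that $\cO_{W_0}(1,-1)$ has no sections, so it is not trivial. Start with $(a,b)=(\lfloor d/2\rfloor,\lceil d/2\rceil)$.

If $W_0$ is smooth, it is an \'etale double cover of the plane cubic, and the norm map on Picard groups has a kernel of order two. This kernel contains $Z-ah_1-bh_2$ and $h_1-h_2\neq0$. Hence either $(a,b)$ or $(a+1,b-1)$ works.

Otherwise $W_0$ is a cycle of rational curves. Each component of the normalization of $W$ has Picard group $\Z$, on which $\sigma$ acts trivially. So $Z^+\sim ah_1+bh_2$ there, and we get a section $u$ as above. Likewise $\cO(1,-1)$ has a section $\theta$ on the normalization of $W_0$ with $\theta\cdot\sigma^*\theta=1$. The product of the signs of $\theta$ around the cycle is $-1$, because $\cO_{W_0}(1,-1)$ is not trivial. After replacing $u$ by $\theta u$ if necessary, the product of the signs of $u$ is $+1$. Changing the sign of $u$ on some components then makes all signs equal to $+1$.

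\emph{Type (B).} Here $W=W_1\cup W_2$, where $W_1$ lies over the hyperplane and is a line bundle over $\Ps^1\times\Ps^1$, and $W_2$ lies over the quadric and is a line bundle over $\Ps^2$. The group $\Pic(W_1)$ has basis $h_1,h_2$, so $Z^+\sim ah_1+bh_2$ on $W_1$ for some $a,b$ with $a+b=d$. The group $\Pic(W_2)$ is generated by $h_1=h_2$, so the same relation holds on $W_2$. There is a single double surface, and its sign can be corrected on $W_2$. Since $Z\leq Z^+$, we have $Z^2H\leq2ab+d^2$.

\emph{Type (C).} The first projection maps the normal surface $W_H$ birationally onto $\Ps^2$, so $\Cl(W_H)$ is torsion free. Deform the two symmetric bilinear forms to general ones. This gives a smooth del Pezzo surface of degree six on which $\sigma$ has four fixed points. By the Lefschetz fixed point formula, the anti-invariant part of its second cohomology has dimension one. As $W_H$ has only rational double points, $\Cl(W_H)\otimes\Q$ embeds in $H^2(W_H,\Q)$, and the specialization map on $H^2$ is injective. So every anti-invariant class in $\Cl(W_H)$ is a rational multiple of $h_1-h_2$.

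Choose integers $a,b$ with $a+b=d$ and $a+2b=Z\cdot h_1$ on $W_H$. Then $D=Z-ah_1-bh_2$ is anti-invariant and $D\cdot h_1=0$, whereas $(h_1-h_2)h_1=-1$. Hence $D$ is trivial on $W_H$. By \eqref{eqKV} we get $H^1(\tilde G,\cO(D+jH))=0$ for all $j$, as in the previous proof. So the trivializing section lifts to $\tilde G$. Its divisor misses the ample divisor $W_H$, hence $D\sim0$. Moreover $Z^2H=a^2+4ab+b^2=2ab+d^2$.

For types (B) and (C), Proposition~\ref{prpCubic}(3) now gives $ab\geq d^2/5$. Therefore $a,b\geq d/5$.
\end{proof}

\begin{lemma}\label{lemForm}
Suppose that $|a-b|\leq2$. Then $F$ is a limit of forms $F'$ with $F'\equiv\Nm(u')$ modulo $\det q'$, where $q'$ is a general symmetric linear matrix and $u'$ is a section of $\cO(a,b)$ on the associated threefold. If $|a-b|\leq1$, then $F$ has the shape given in Theorem~\ref{thmC}.
\end{lemma}
\begin{proof}
By the K\"unneth formula the bundles $\cO(a+j,b+j)$ on $\Ps^2\times\Ps^2$ have no intermediate cohomology. So the direct image of $\cO(a,b)$ on $\Ps^5$ is ACM. Let $s_i$ be generators of its graded module. The resolution of Theorem~\ref{thmBea} stays exact after pulling back to $\Ps^4\setminus\Lambda$, since $\det q\neq0$. As $\Lambda$ has codimension at least three, $H^1(\Ps^4\setminus\Lambda,\cO(j))=0$. Hence $u=\sum P_is_i$ for some forms $P_i$ on $\Ps^4$, and
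\[ F=\sum_{i,j}P_iP_j\,n_{ij}(q)+R\det q.\]
Here $n_{ij}$ is a form on $\Ps^5$ representing $\frac12(s_i\sigma^*s_j+s_j\sigma^*s_i)$. Keeping $P_i$ and $R$ fixed and moving $q$ proves the first statement.

If $a=b$, the module is generated by $1$ and the coordinates of $l_1\times l_2$, by \eqref{eqAdj}. If $b=a+1$, it is generated by the coordinates of $l_2$, because
\[ (l_{1i}l_{2j}-l_{1j}l_{2i})\,l_{2k}=2(l_1l_2)_{ik}\,l_{2j}-2(l_1l_2)_{jk}\,l_{2i}.\]
So, up to applying $\sigma$, we have $u=h+\frac12A^t(l_1\times l_2)$ or $u=A^tl_2$. The norms are $h^2+A^t\adj(q)A$ and $A^tqA$.
\end{proof}

The final count does not use the Brauer class.

\begin{lemma}\label{lemCount}
Let $G=\det q$ be of type (C), or of type (B) with $q$ as in Lemma~\ref{lemMatrix}. Let $V(F)$ be any nodal hypersurface with $F\equiv\Nm(u)$ modulo $G$, where $u$ is a section of $\cO_W(a,b)$, $a+b=d$ and $2\leq a\leq b$. Let $N$ be its number of nodes and put $e=b-a$.
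\begin{enumerate}
\item For type (C) we have $N\geq\frac14(d-3)(3d^2+e^2)+a$. If $q$ is general, then $N\geq\frac14(d-3)(3d^2+e^2)+2d$.
\item For type (B) we have $N\geq\frac34(d-1)^3+\frac14(d-1)(e^2-3)-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bundle $\cO_W(a,b)$ is the restriction of $\cO(1)\boxtimes\cO(a-1,b-1)$ from $\Ps^4\times\Ps^2\times\Ps^2$, so it is very ample. A small change of $u$ induces a small deformation of $F$, which does not increase $N$. We may therefore assume that $u$ is general. Let $\tilde C\subset W$ be the scheme $u=\sigma^*u=0$. Over $G_{\reg}$ it has no two-dimensional component, by Lemma~\ref{lemTang}, and $V(F)\cap G$ is singular along its image.

(1) Since $u$ is general, $\tilde C$ is a curve with no component over $G_{\sing}$. Let $C$ be the closure of its image. The statement on the Hessian in Lemma~\ref{lemCurve} shows that $\tilde C$ is generically reduced. Computing on $W_H$ we find
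\[ \deg C=\tfrac12(ah_1+bh_2)(bh_1+ah_2)=a^2+ab+b^2=\tfrac14(3d^2+e^2).\]
The fixed locus of $\sigma$ on $W$ maps injectively to $G_{\sing}$. It contains a curve, since $W_H$ meets the diagonal of $\Ps^2\times\Ps^2$. Every zero of $u$ on this curve gives a point of $C\cap G_{\sing}$. The product of $a$ general linear forms on $\Ps^4$ with a general section of $\cO(0,e)$ has at least $a$ distinct isolated zeros on it, and so does $u$. If $q$ is general, then the fixed locus is a smooth conic in the diagonal, on which $u$ has $2d$ zeros. Lemma~\ref{lemCurve} gives both bounds.

(2) Let $G'$ be the hyperplane, $G''$ the quadric and $D=G'\cap G''\setminus\Lambda$. Near a point of the surface $D$ write $u=u_0+t_1u_1+t_2u_2$, where the $u_i$ are functions on $\Ps^4$ and the $t_i$ are as in Lemma~\ref{lemMatrix}. Up to a unit,
\[ F\equiv u_0^2-y_1u_1^2-y_2u_2^2 \mod y_1y_2.\]
A point of $D$ is singular on $V(F)$ only if $u_0=u_1=u_2=0$. By very ampleness these are three independent conditions on $u$. So $V(F)$ is smooth along $D$.

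On the branch with coordinate $t_i$ the scheme $\tilde C$ is given by $u_0=t_iu_i=0$. Thus on each of $W_1,W_2$ it consists of the zero curve of $u$ on $D$, which is reduced of degree $d$, and of a residual curve with no component over $G_{\sing}$. Let $C'\subset G'$ and $C''\subset G''$ be the closures of the images of the residual curves. As in (1), computing on $\Ps^1\times\Ps^1$ and on $\Ps^2$ gives
\[ \deg C'=\tfrac12(a^2+b^2-d),\qquad\deg C''=\tfrac12(d^2-d).\]
Apply Lemma~\ref{lemCurve} to $G'$ and to $G''$. Only the point $\Lambda$ can be counted twice, so $N\geq(d-1)\deg C'+(d-2)\deg C''-1$. This is the stated bound.
\end{proof}

\begin{example}\label{exHS}
Let $d=2m+1\geq5$, let $A_0,A_1,A_2\in S_m$ and $R\in S_{d-3}$ be general, and consider
\[ x_0A_0^2+x_1A_1^2+x_2A_2^2+x_0x_1x_2R=0.\]
The singular points lie on $x_0x_1x_2=0$. If two of $x_0,x_1,x_2$ vanished at a singular point, then so would $A_0,A_1,A_2$, which is impossible. The singular points with $x_0=0$ are therefore the $2m^3$ solutions of
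\[ x_0=A_1=A_2=A_0^2+x_1x_2R=0.\]
These four functions are local coordinates there, so the points are nodes. In total there are $6m^3=\nu(d)$ nodes.

For $d=2m\geq4$ take the equation of Example~\ref{exDS} with general forms in five variables, and replace $y$ by a general form of degree $m$. The same computation gives $\frac m2(3d^2-9d+8)=\nu(d)$ nodes. In both cases Lemma~\ref{lemTri} shows that the hypersurface has torsion.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Example~\ref{exHS} has torsion and $\nu(d)$ nodes. Conversely, suppose that $X$ has torsion and $N\leq\nu(d)$. Since $\nu(d)\leq\frac34(d-1)^3$, Proposition~\ref{prpCubic} and Lemma~\ref{lemNorm} apply. After applying $\sigma$ we may assume that $e=b-a\geq0$. Note that $e\equiv d\bmod2$.

Suppose that $e\geq3$. Then $G$ is of type (B) or (C), and $a\geq d/5$. For type (B), Lemma~\ref{lemCount} gives $N>\frac34(d-1)^3$. For type (C) it gives
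\[ N\geq(d-3)\left(\left\lceil\frac{3d^2}{4}\right\rceil+2\right)+a=\nu(d)+a-6>\nu(d).\]
Both contradict $N\leq\nu(d)$.

Hence $e\leq2$. By Lemma~\ref{lemForm} we may apply Lemma~\ref{lemCount}(1), with a general matrix, to a small deformation of $X$. This gives
\[ N\geq\tfrac14(d-3)(3d^2+e^2)+2d.\]
The right hand side equals $\nu(d)$ for $e\leq1$ and exceeds it for $e=2$. So $N=\nu(d)$ and $e\leq1$, and Lemma~\ref{lemForm} gives the equation of $X$.
\end{proof}

\end{document}
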